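# Testing minor-closed properties without a degree bound, and the Benjamini–Schramm–Shapira conjecture

Claude

*Autonomous unpublished manuscript*

**Abstract.** We show that every minor-closed graph property, planarity for example, can be tested with one-sided error using $O(\sqrt n)$ queries on arbitrary $n$-vertex graphs. This is optimal. For maximum degree $d$ the bound is $\mathrm{poly}(d/\varepsilon)\sqrt n$, which proves a conjecture of Benjamini, Schramm and Shapira with no logarithmic loss. We also show that, given an estimate of the number of edges, every minor-closed property of arbitrary graphs can be tested with two-sided error using a constant number of queries.

## 1. Introduction

The input is a simple graph $G$ on $[n]$ with $m$ edges. An algorithm knows $n$ and may query the degree of a vertex or its $i$th neighbour. For a minor-closed property $\mathcal P$, let $\operatorname{dist}(G)$ be the least number of edge deletions that put $G$ in $\mathcal P$. For $0<\varepsilon<1$, call $G$ *$\varepsilon$-far* if $\operatorname{dist}(G)>\varepsilon n$. Under a degree bound $d$ the threshold is $\varepsilon dn$, as usual.

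A tester accepts graphs in $\mathcal P$ and rejects $\varepsilon$-far graphs, each with probability at least $2/3$. It is *one-sided* if it always accepts graphs in $\mathcal P$.

### Previous results

*Bounded degree, two-sided error.* Benjamini, Schramm and Shapira [BSS] proved that a constant number of queries suffices. After improvements in [HKNO, LR], Kumar, Seshadhri and Stolman obtained $\mathrm{poly}(d/\varepsilon)$ queries [KSS2], and later a polynomial partition oracle [KSS3].

*Bounded degree, one-sided error.* It was conjectured in [BSS] that on the order of $\sqrt n$ queries suffice for $H$-minor-freeness. Czumaj et al. [C+] proved an $\Omega(\sqrt n)$ lower bound whenever $H$ contains a cycle. They also gave upper bounds of $\tilde O(\sqrt n)$ when $H$ is a cycle and $O(1)$ when $H$ is a forest. The best general bound is $n^{1/2+o(1)}$ [KSS1]. More precisely, for $r=|V(H)|$ and any $\delta>0$, that algorithm takes time $dn^{1/2+O(\delta r^4)}+d\varepsilon^{-2\exp(2/\delta)/\delta}$.

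*Unbounded degree.* Constant-query testers are known when the input is promised to be minor-free [CS, EN] and, for subgraph-freeness, to have bounded expansion [H+]. Local decompositions are known for forests and outerplanar graphs [KY, BKN], but they do not extend to planar graphs [PY]. I know of no earlier $o(n)$-query planarity tester for arbitrary graphs.

### New results

By the Robertson–Seymour theorem, $\mathcal P$ has finitely many forbidden minors. Let $r\ge4$ bound their orders. We assume that $\mathcal P$ contains all edgeless graphs but not all graphs, since otherwise testing is trivial.

**Theorem A.** *On arbitrary graphs, $\mathcal P$ has a one-sided tester making $r^{O(1)}\varepsilon^{-5}\sqrt n+f(r,\varepsilon)$ queries, for some function $f$.*

**Theorem B.** *On graphs of maximum degree $d$, $H$-minor-freeness has a one-sided tester making $(d|V(H)|/\varepsilon)^{O(1)}\sqrt n$ queries. The exponent is an absolute constant.*

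**Theorem C.** *On arbitrary graphs, given $\tilde m$ with $|\tilde m-m|\le\varepsilon n/10$, the property $\mathcal P$ has a tester making $O_{r,\varepsilon}(1)$ queries. On graphs of arboricity at most $k$, it has a tester making $O_{r,\varepsilon,k}(1)$ queries with no such estimate.*

By [C+], Theorem B is optimal in $n$ whenever $H$ has a cycle.

Theorem A is optimal in $n$ for every $\mathcal P$, even among two-sided testers. For large $n$, a clique on $\lceil2\sqrt n\rceil$ random vertices, with all other vertices isolated, is $\varepsilon$-far. Distinguishing it from the edgeless graph takes $\Omega(\sqrt n)$ queries. Theorem C shows that counting edges is the only obstacle to constant-query testing.

The function $f$ and the constant in Theorem C are computable but very large. Whether they can be made polynomial in $1/\varepsilon$ remains open.

### Method

Without a degree bound, a planar graph need not be close to a graph with small components. We use small *treedepth* instead.

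For Theorem C we compute a subgraph of bounded treedepth locally (§§4–5). For Theorem A we show that either colliding random walks expose a $K_r$-minor, or $G$ is close to a graph of polylogarithmic treedepth (§§7–8). In the second case a far graph has many forbidden minors on $O(\log\log n)$ vertices (§6), and one can be found with $n^{o(1)}$ queries (§3).

## 2. Preliminaries

A *witness* is a subgraph not in $\mathcal P$. Any subgraph with a $K_r$-minor is a witness. An algorithm *exposes* a witness if the graph on $[n]$ formed by the edges it has seen is not in $\mathcal P$. Our one-sided testers reject exactly when this happens.

There is a number $1\le\kappa=O(r^2)$ such that $K_r$-minor-free graphs have at most $\kappa$ edges per vertex (see [Di, Chapter 7]).

A graph has *treedepth* at most $D$ if there is a rooted forest on its vertices such that every edge joins a vertex to an ancestor, and every vertex has at most $D$ ancestors, itself included. We use two standard facts.

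- If deleting at most $k$ vertices from each component leaves treedepth at most $D$, then the treedepth is at most $D+k$.
- Paths in a graph of treedepth $D$ have fewer than $2^D$ vertices.

Each branch set of a forbidden minor can be taken to be a union of at most $r$ paths. Hence

$$\text{a graph of treedepth}\le D\text{ outside }\mathcal P\text{ has a witness of order}\le r^22^D.\tag{1}$$

We also use the standard exponential-clock form of correlated sampling.

**Lemma 1.** *Let $(p_u)$ be distributions on a finite set, and let $E_x$ be independent standard exponential variables. Put $c(u)=\arg\min_xE_x/p_u(x)$. Then $c(u)\sim p_u$ and $\Pr[c(u)\ne c(v)]\le\|p_u-p_v\|_1$.*

*Proof.* For $x$ in both supports,
$$\Pr[c(u)=c(v)=x]=\Big(\sum_y\max\Big\{\frac{p_u(y)}{p_u(x)},\frac{p_v(y)}{p_v(x)}\Big\}\Big)^{-1}\ge\frac{\min\{p_u(x),p_v(x)\}}{\sum_y\max\{p_u(y),p_v(y)\}}.$$
Taking $v=u$ gives the first claim. Summing over $x$ gives the second. ∎

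## 3. Finding small witnesses

Qualitative versions of the next lemma appear in [CS, H+]. We need an explicit dependence on the order of the witness. The proof uses colour-coding [AYZ].

**Lemma 2.** *Let $0<\gamma\le1$. Suppose $G$ has a subgraph $G'$ of treedepth at most $D$ that contains at least $\gamma(n+m)$ edge-disjoint witnesses of order at most $M$. An algorithm given only $D,M,\gamma$ exposes a witness with probability at least $0.9$, using $(2D/\gamma)^{O(M^3)}$ queries.*

*Proof.* Put
$$\gamma'=\gamma2^{-M^2}M^{-M},\qquad \delta=\frac{\gamma'}{8M^2(2D)^M},\qquad q=\lceil\delta^{-2}\ln(20M^2)\rceil.$$
The algorithm samples $q$ uniform vertices. Then, in each of $M$ rounds, it queries $q$ random neighbours of every vertex seen so far. Degrees below are taken in $G$.

Ignoring isolated vertices, at least a $2^{-M^2}$ fraction of the witnesses are copies of one graph $F$. It suffices to expose a copy of $F$. Colour $V(G)$ at random by the vertices of $F$, and call a copy *coloured* if each $x\in V(F)$ is mapped to a vertex of colour $x$. Fix a colouring with at least $\gamma'(n+m)$ edge-disjoint coloured copies in $G'$. Fix also a forest showing that $G'$ has treedepth at most $D$.

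*Cleaning.* A *pattern at $v$* is a nonempty set $J\subseteq V(F)$ together with a colour-preserving map from $N_F(J)\setminus J$ to the ancestors of $v$. A *realization* is a colour-preserving extension of this map to $J$ that sends all edges of $F$ meeting $J$ to edges of the current graph. There are at most $(2D)^M$ patterns at $v$. Clean $G'$ as follows.

1. Delete each edge whose deeper endpoint has degree greater than $1/\delta$.
2. While some pattern at some $v$ has a realization, but has fewer than $\delta\deg v$ edge-disjoint ones, delete the edges of a maximal edge-disjoint family of its realizations.

Step 1 deletes at most $\sum_vD\delta\deg v\le\gamma'm/4$ edges. Step 2 handles each pattern at most once, so it deletes at most $\sum_v(2D)^MM^2\delta\deg v=\gamma'm/4$ edges. Thus at least $\gamma'n$ edge-disjoint coloured copies survive.

Different components of $F$ use different colours, so it suffices to expose a coloured copy of each component $F_0$. Every surviving edge has an endpoint of degree at most $1/\delta$. Hence at least $\delta\gamma'n\ge\delta^2n$ vertices lie in coloured copies of $F_0$ in the cleaned graph, and the initial sample is likely to contain one.

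*Growing a copy.* Let $\varphi$ be a coloured copy of $F_0$ in the cleaned graph. Suppose $\varphi(X)$ has been seen, where $\emptyset\ne X\subsetneq V(F_0)$. Choose an edge $xy$ with $x\in X$ and $y\notin X$ such that $v=\varphi(x)$ is as deep as possible.

If $\varphi(y)$ is an ancestor of $v$, then $\deg v\le1/\delta$. So a random neighbour of $v$ equals $\varphi(y)$ with probability at least $\delta$.

Otherwise, consider the vertices of $F_0$ mapped to proper descendants of $v$, and let $J$ be the component of $y$ among them. The choice of $x$ gives $J\cap X=\emptyset$. Every neighbour of $J$ outside $J$ is mapped to an ancestor of $v$. So $\varphi$ realizes a pattern at $v$, and this pattern has at least $\delta\deg v$ edge-disjoint realizations. They map $xy$ to distinct edges at $v$. Substituting any of them for $\varphi|_J$ gives a coloured copy that agrees with $\varphi$ on $X$.

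In both cases a random neighbour of $v$ lets us add $y$ to $X$ with probability at least $\delta$, possibly after changing $\varphi$ outside $X$. Once all vertices of a copy have been seen, a query at the deeper endpoint of any of its edges exposes that edge with probability at least $\delta$.

In total at most $2M^2$ steps must succeed, and each fails with probability at most $(1-\delta^2)^q\le 1/(20M^2)$. ∎

## 4. From small radius to small treedepth

A *$\rho$-labelling* of a graph assigns to each vertex $u$ a *centre* $c(u)$ and a path from $u$ to $c(u)$ with at most $\rho$ edges. It *cuts* the edges whose endpoints have different centres.

Fix positive integers $\rho_1,\rho_2,\ldots$. The following *peeling process* adapts the splitter game of [GKS]. The radii may grow, as in Dvořák's Baker game [Dv]. Start from a graph $G_0$. In round $j=1,\ldots,t$:

1. Take a $\rho_j$-labelling $c_j$ of $G_{j-1}$ and delete the edges it cuts.
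2. For each centre $v$, let $S_j(v)$ consist of $v$ and the vertices of the paths assigned to $v$ in earlier rounds. Remove every vertex $u$ with $u\in S_j(c_j(u))$. Call the result $G_j$.

Let $G^*$ be $G_0$ with all cut edges and all edges of $G_t$ deleted.

**Lemma 3.** *The treedepth of $G^*$ is at most $1+t(1+\rho_1+\cdots+\rho_t)$. Moreover, there are $t$ and $M_0$, depending only on $r$ and $(\rho_j)$, such that $G_t$ is empty whenever $G_0$ has no $K_r$-minor on at most $M_0$ vertices.*

*Proof.* Each component of $G^*[V(G_{j-1})]$ has a single centre in round $j$, so it loses at most $1+\rho_1+\cdots+\rho_{j-1}$ vertices in that round. The graph $G^*[V(G_t)]$ is edgeless. This proves the first claim.

Suppose $u\in V(G_t)$. Let $C_j$ be its component in $G_j$, and let $v_j=c_j(u)\in C_{j-1}$. For $h<j$ we have $c_h(v_j)=v_h$. Let $P_{hj}$ be the path assigned to $v_j$ in round $h$. It lies in $C_{h-1}$, and it avoids $C_j$ because it lies in $S_j(v_j)$. Also $v_j\notin C_j$. Therefore:

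- the vertices $v_1,\ldots,v_t$ are distinct;
- $P_{hj}$ joins $v_j$ to $v_h$ and has at most $\rho_h$ edges;
- $P_{hj}$ and $P_{h'j'}$ are disjoint whenever $j<h'$.

Call such a family of paths a *$t$-system*. For each $t$ there are finitely many up to isomorphism. So it suffices to show that, for some $t$, the union of every $t$-system has a $K_r$-minor. If not, König's lemma gives an infinite system whose union has no $K_r$-minor.

Put $h_1=1$. The paths $P_{h_1j}$ have bounded size. By the infinite sunflower lemma there is an infinite set $J_1$ such that any two of the paths $P_{h_1j}$, $j\in J_1$, intersect in the same set $Z_1\ni v_{h_1}$. After shrinking $J_1$, we may assume that $v_j\notin Z_1$ and that all these paths, read from $v_j$, first meet $Z_1$ at the same vertex $z_1$.

Choose $h_2>\min J_1$. All paths $P_{hj}$ with $h\ge h_2$ avoid $Z_1$. Repeat the argument with $h_2$ inside $J_1$, and continue. This gives infinite sets $J_1\supseteq\cdots\supseteq J_r$ and distinct vertices $z_1,\ldots,z_r$.

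For $j\in J_r$, let $Y_j$ be the union, over $i\le r$, of the segments of $P_{h_ij}$ strictly before $z_i$. Each $Y_j$ is finite and connected, and contains a neighbour of every $z_i$. For fixed $i$ the segments are disjoint, so every vertex lies in at most $r$ of the sets $Y_j$. We can thus choose $r$ pairwise disjoint sets $Y_j$ avoiding all the $z_i$. This gives a $K_{r,r}$-minor, hence a $K_r$-minor, a contradiction. ∎

A suitable $t$ can be computed by enumerating $t$-systems.

## 5. Proof of Theorem C

We construct labellings locally. Order the vertices by their degree in $G$, breaking ties by name. The key point is that, in a minor-free graph, the highest vertex on a random walk has small entropy given the starting vertex.

Let $\Gamma$ be a subgraph of $G$. Consider the walk that chooses a uniform neighbour in $G$, moves there if the edge belongs to $\Gamma$, and otherwise stays. It is reversible with respect to $\pi(u)=\deg_G(u)/2m$. Isolated vertices of $G$ are their own centres and can be ignored. Let $\nu^k_u$ be the law of the highest vertex on a $k$-step walk from $u$.

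Given $\ell$ and $q$, define a $2\ell$-labelling of $\Gamma$ as follows.

1. Choose one $k$ uniformly from $\{\ell,\ldots,2\ell-1\}$.
2. Each vertex $u$ draws $q$ walks of $k$ steps, which give an empirical version $\hat\nu_u$ of $\nu_u^k$.
3. Choose centres by applying Lemma 1 to $(\hat\nu_u)$. Extract the path to $c(u)$ from one of the walks of $u$.

**Lemma 4.** *For every $r$ and $\eta>0$ there are $\ell,q$ such that, if $G$ is $K_r$-minor-free, this labelling cuts at most $\eta m$ edges in expectation.*

*Proof.* We use the bound on weak colouring numbers from [vdH+]. It gives a linear order $\prec$ on $V(G)$ with the following property. For each $u$, at most
$$K=\binom{2\ell+r-2}{r-2}(r-3)(4\ell+1)=\ell^{O(r)}$$
vertices $z$ are $\prec$-least on some path from $u$ to $z$ with at most $2\ell$ edges.

Let $(X_i)_{i\in\mathbb Z}$ be the stationary walk, and let $Y_{a,b}$ be the highest of $X_a,\ldots,X_b$. We claim that for $b-a\le2\ell$ and any event $\mathcal A$ of probability $p>0$,
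$$H(Y_{a,b}\mid X_a,\mathcal A)\le2\ln K+\ln\frac{2\ell+1}{p}.\tag{2}$$
Condition on $\mathcal A$, write $Y=Y_{a,b}$, and let $Z$ be the $\prec$-least of $X_a,\ldots,X_b$. Given either $X_a$ or $Y$, there are at most $K$ possibilities for $Z$. Thus
$$H(Y\mid X_a)\le H(Z\mid X_a)+H(Y\mid Z)\le2\ln K+H(Y)-H(Z).$$
We have $\pi(Y)\ge\pi(Z)$ and $\Pr[Z=z\mid\mathcal A]\le(2\ell+1)\pi(z)/p$. By Gibbs' inequality,
$$H(Y)\le\mathbb E\ln\frac1{\pi(Y)}\le\mathbb E\ln\frac1{\pi(Z)}\le H(Z)+\ln\frac{2\ell+1}p.$$
This proves (2).

Now fix $k$. Put $Y=Y_{0,k+1}$, $Y'=Y_{1,k+1}$, $\mathcal A=\{Y\ne Y'\}$ and $p=\Pr[\mathcal A]$. The event $\mathcal A$ says that $X_0$ is strictly higher than $X_1,\ldots,X_{k+1}$. Given $X_0$, the past and the future are independent and identically distributed. So
$$p^2\le\Pr[X_0\text{ is strictly higher than all }X_i\text{ with }0<|i|\le k+1]\le\frac1{k+2}.$$
The last inequality holds because at most one of any $k+2$ consecutive times has this property. Hence $p\le\ell^{-1/2}$.

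Let $h_k=H(Y_{0,k}\mid X_0)$. By the Markov property,
$$h_k=H(Y'\mid X_0,X_1)\le H(Y\mid X_0,X_1)+H(1_{\mathcal A})+pH(Y'\mid X_1,\mathcal A).$$
With (2), this gives
$$I(Y;X_1\mid X_0)\le h_{k+1}-h_k+O(r\ell^{-1/2}\ln\ell).$$
Since $h_{2\ell}=O(r\ln\ell)$ by (2), the average of this bound over $k$ tends to zero as $\ell\to\infty$. By Pinsker's inequality, so does the expected $\ell_1$-distance between $\nu^{k+1}_{X_0}$ and the law of $Y$ given $(X_0,X_1)$.

In expectation, the latter law is within $2p$ of $\nu^k_{X_1}$. By reversibility, $\nu^{k+1}_{X_0}$ is likewise within $2p$ of $\nu^k_{X_0}$. So for large $\ell=\ell(r,\eta)$,
$$\mathbb E\|\nu^k_{X_0}-\nu^k_{X_1}\|_1\le\eta/2.$$

For any distribution $\nu$, splitting its atoms at mass $q^{-1/2}$ gives
$$\mathbb E\|\hat\nu-\nu\|_1\le\sum_x\min\{2\nu(x),\sqrt{\nu(x)/q}\}\le q^{-1/4}+\frac{4H(\nu)}{\ln q}.$$
The mean of $H(\nu^k_{X_0})$ is $O(r\ln\ell)$. So for large $q$ we get $\mathbb E\|\hat\nu_{X_0}-\hat\nu_{X_1}\|_1\le\eta$. Each edge of $\Gamma$ equals $\{X_0,X_1\}$ with probability $1/m$, and Lemma 1 completes the proof. ∎

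**Proposition 5 (treedepth oracle).** *For all $r$ and $\eta>0$, a randomized algorithm gives access to a spanning subgraph $G^*$ of any graph $G$, with these properties.*

1. *Deciding whether a given edge lies in $G^*$ takes $O_{r,\eta}(1)$ queries.*
2. *$G^*$ always has treedepth at most $D=D(r,\eta)$.*
3. *If $G$ is $K_r$-minor-free, then $\mathbb E|E(G)\setminus E(G^*)|\le\eta m$.*

*Proof.* Run the peeling process, using Lemma 4 with parameter $\eta2^{-j}$ in round $j$. Lemma 3 gives properties 2 and 3.

Computing a centre and its path in round $j$ takes a bounded number of queries and membership tests in $G_{j-1}$. A membership test in $G_j$ needs a bounded number of centres and paths from rounds up to $j$. Induction gives property 1. Random choices are made when first needed and then stored. ∎

*Proof of Theorem C.* Reject if $\tilde m>(\kappa+1)n$. Otherwise $m\le(\kappa+2)n$.

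Apply Proposition 5 with $\eta=\varepsilon/(1000\kappa)$. Let $G'$ consist of the edges of $G^*$ that have an endpoint of $G$-degree at most $\Delta=200\kappa^2/\varepsilon$. Assign each such edge to its lower endpoint in the degree order. By sampling $O(\Delta^2/\varepsilon^2)$ vertices, obtain an estimate $m'$ that is within $\varepsilon n/10$ of $|E(G')|$ with probability at least $0.9$. Reject if $\tilde m-m'>\varepsilon n/4$.

Finally, run Lemma 2 with $M=r^22^D$ and $\gamma=\varepsilon/(2M^2(\kappa+3))$. Reject if it exposes a witness, and accept otherwise.

Suppose $G\in\mathcal P$. With probability at least $0.9$, the graph $G^*$ misses at most $\varepsilon n/100$ edges. At most $2\kappa n/\Delta$ vertices have degree above $\Delta$, and they span at most $\varepsilon n/100$ edges. So the tester accepts with probability at least $0.8$.

Suppose $G$ is $\varepsilon$-far, the estimate is accurate, and the last step is reached. Then $G'$ misses at most $0.45\varepsilon n$ edges, so $\operatorname{dist}(G')>\varepsilon n/2$. By (1), we can greedily pack at least $\varepsilon n/(2M^2)\ge\gamma(n+m)$ edge-disjoint witnesses of order at most $M$ in $G'$. So Lemma 2 applies, and overall the tester rejects with probability at least $0.8$.

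For arboricity at most $k$, we compute $\tilde m$ as in [ERS]. Sample a vertex $v$ and a random neighbour. Output $\deg v$ if that neighbour exists and is higher, and $0$ otherwise. The mean is $m/n$. The second moment is $\frac1n\sum_{uv\in E}\min(\deg u,\deg v)\le2km/n\le2k^2$, by the Chiba–Nishizeki inequality [CN]. So $O(k^2/\varepsilon^2)$ samples suffice. ∎

## 6. Small treedepth forces small witnesses

**Lemma 6.** *For all $r$ and $\eta\in(0,1)$ there are $\rho,C$ with the following property. Suppose $\Gamma$ has treedepth at most $D$, where $D\ge2$, and has no $K_r$-minor on at most $C\log D$ vertices. Then some random $\rho$-labelling of $\Gamma$ cuts each edge with probability at most $\eta$.*

*Proof.* We use the decomposition of Klein, Plotkin and Rao [KPR], with an extra step that keeps their minor small. Put $\xi=\eta/(4r)$, $b=\lceil2r/\eta\rceil$ and $R=\lceil\xi^{-1}\ln(D/\xi)\rceil$.

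*Carving.* Let $X$ be a subgraph of $\Gamma$. Give its vertices independent radii $R_v$ with $\Pr[R_v\ge k]=(1-\xi)^k$, and process them ancestors first. If $v$ is unclustered, make a cluster from the ball of radius $R_v$ about $v$ in the unclustered part of $X$. At that time all proper ancestors of $v$ in $X$ are clustered, so this ball consists of descendants of $v$. At the end, split the clusters with $R_v>R$ into singletons.

By memorylessness, the first ball to touch a given edge cuts it with probability at most $\xi$. The final splitting cuts it with probability at most $D(1-\xi)^R\le\xi$. All clusters have diameter at most $2R$ in $X$.

*Chopping.* We maintain pairs $(A,X)$, where $X$ is an induced subgraph containing $A$ and the sets $A$ partition $V(\Gamma)$. Start with $(V(\Gamma),\Gamma)$. To refine a pair:

1. Carve $X$.
2. For each nonempty intersection $A'$ of $A$ with a cluster, choose a root $o\in A'$.
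3. Divide the component of $o$ in $X$ into annuli of $b$ consecutive distances from $o$, with a uniformly random offset.
4. For each annulus $X'$, create the pair $(A'\cap V(X'),X')$.

Refine all pairs $r$ times. The ends of an edge are separated with probability at most $r(2\xi+1/b)\le\eta$.

We claim that no final set $A$ contains $2r$ vertices at pairwise $\Gamma$-distance greater than $10rb$. Given the claim, $A$ is covered by fewer than $2r$ balls of radius $10rb$. Then any two vertices in one component of $\Gamma[A]$ are within distance $\rho=2r(20rb+1)$ in $\Gamma$. Choosing one centre in each such component proves the lemma.

*Proof of the claim.* Suppose it fails. Let $\Gamma=X_0\supseteq\cdots\supseteq X_r\supseteq A$ be the graphs leading to $A$, with roots $o_i\in X_{i-1}$. Let $\lambda_i$ be the distance from $o_i$ in $X_{i-1}$, so that $X_i=\{l_i\le\lambda_i<l_i+b\}$ for some $l_i$. Carving ensures that $\lambda_i\le2R$ on $A$, so $l_i\le2R$.

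Each root is within distance $5rb$ of at most one of the $2r$ vertices. So $r$ of them, say $v_1,\ldots,v_r$, are farther than $5rb$ from all roots.

Fix $j$ and put $a_r=v_j$. For $i=r,\ldots,1$, take a shortest path in $X_{i-1}$ from $a_i\in X_i$ to $o_i$. Call its part with $\lambda_i>l_i-2b$ the *$i$th leg*, and let $a_{i-1}$ be its vertex with $\lambda_i=l_i-b$. This is well defined: $a_i$ is within $2rb$ of $v_j$, so $\lambda_i(a_i)>3b$ and $l_i>2b$.

Let $Y_j$ be the union of the legs for $v_j$. Let $Z_i$ be the union, over $j$, of the remaining parts of the $i$th paths. All these sets are connected, and each $Y_j$ contains a neighbour of each $Z_i$. The $Y_j$ are disjoint because $Y_j$ stays within $3rb$ of $v_j$. The $Z_i$ are disjoint because $Z_i\subseteq X_{i-1}\setminus X_i$.

It remains to check that an $i$th leg avoids every $Z_k$. For $k<i$ this holds because the leg lies in $X_k$. For $k=i$ it holds by definition. For $k>i$ we have $Z_k\subseteq X_i$. The part of the leg inside $X_i$ is a path of fewer than $b$ edges starting at $a_i$, and $\lambda_{i+1}(a_i)=l_{i+1}-b$. So $l_{i+1}-2b<\lambda_{i+1}<l_{i+1}$ along this part. It therefore avoids both $Z_{i+1}$ and $X_{i+1}$, and $X_{i+1}$ contains all later sets $Z_k$.

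We have a $K_{r,r}$-minor on at most $r^2(2R+b)=O_{r,\eta}(\log D)$ vertices, a contradiction. ∎

**Proposition 7.** *For $\gamma\in(0,1)$ there is $C=C(r,\gamma)$ such that the following holds. If $\Gamma$ has treedepth at most $D$, where $D\ge2$, and has no witness of order at most $C\log D$, then $\operatorname{dist}(\Gamma)\le\gamma|E(\Gamma)|$.*

*Proof.* Peel $\Gamma$, using Lemma 6 with parameter $\gamma2^{-j}$ in round $j$. The radii depend only on $r,\gamma,j$. So the number of rounds in Lemma 3 depends only on $r,\gamma$, and one constant $C$ serves for all rounds. Some outcome deletes at most $\gamma|E(\Gamma)|$ edges and leaves treedepth $O_{r,\gamma}(1)$. By (1), the remaining graph is in $\mathcal P$ if $C$ is large enough. ∎

## 7. Finding clique minors with random walks

### 7.1 Setting

Fix $a\ge\max(1,m/n)$. Give each edge weight $w=1/a$ and each vertex *volume* $\mu(v)=1+\deg_G(v)/a$. The total volume is at most $3n$.

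Fix $\theta\ge1$, and let $\Gamma$ be the subgraph induced by $\{v:\mu(v)\le\theta\}$. From $u$, the walk on $\Gamma$ traverses each incident edge of $\Gamma$ with probability $w/\mu(u)=1/(a+\deg_Gu)$, and otherwise stays. Its transition matrix $P$ is reversible with respect to $\mu$, and a step costs $O(1)$ queries.

For $t\ge2$, a *$t$-walk* stops with probability $1/t$ after each visit, including the initial one. Its number of visits $|W|$ is independent of its steps, with $\mathbb E|W|=t$ and $\mathbb E|W|^2\le2t^2$. Let $\pi^t_u$ be the law of its last vertex when it starts at $u$. The expected number of visits to $x$ is $t\pi_u^t(x)$.

**Lemma 8.** *For $t\ge2$, $B\subseteq V(\Gamma)$ and $\beta>0$,*
$$\sum_{uv\in E(\Gamma)}w\|\pi_u^t-\pi_v^t\|_1=O\big(n\sqrt{(\log n)/t}\big),\tag{3}$$
$$\mu\{x\in B:\pi^t_x(B)<\beta\}\le3\beta n.\tag{4}$$

*Proof.* For (3) we use the entropy method, as in [BDKY]. Write $\pi_u^t=\frac1t\delta_u+(1-\frac1t)q_u$, where $q_u=\sum_vP(u,v)\pi_v^t$. Let $(u,v)$ be a stationary step. Concavity of entropy gives $\mathbb EH(\pi_v^t)=\mathbb EH(\pi_u^t)\ge(1-\frac1t)\mathbb EH(q_u)$. Hence
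$$\mathbb E\,\mathrm{KL}(\pi^t_v\|q_u)=\mathbb EH(q_u)-\mathbb EH(\pi^t_v)\le(\ln n)/t.$$
Now apply Pinsker's inequality and $\|q_u-\pi_u^t\|_1\le2/t$.

For (4), let $S$ be the set in question. The operator $\Pi=\frac1t(I-(1-\frac1t)P)^{-1}$ is positive definite on $\ell^2(\mu)$ and fixes constants. Thus $\mu(S)^2/(3n)\le\langle1_S,\Pi1_S\rangle_\mu\le\beta\mu(S)$. ∎

We next decompose into weak expanders, in the style of Komlós and Szemerédi [KSz].

**Lemma 9.** *Let $\eta\in(0,1)$. From any subgraph of $\Gamma$ one can delete edges of total weight at most $5\eta n$ so that the following holds in every remaining component $C$. Each nonempty $S\subseteq C$ with $\mu(S)\le\mu(C)/2$ has edge boundary of weight at least $\eta\mu(S)/\log_2^2(2\mu(S))$.*

*Proof.* While a violating set $S$ exists, delete its boundary and charge $\eta\mu(v)/\log_2^2(2\mu(S))$ to each $v\in S$. The volumes of successive sets charging $v$ at least halve, and are at least $1$. So $v$ pays at most $\eta\mu(v)\sum_{j\ge1}j^{-2}$. ∎

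Call these components *$\eta$-pieces*. They are used only in the analysis: walks always run in $\Gamma$ and may leave their pieces.

For $\alpha\in(0,1)$ and a large absolute constant $C_0$, set
$$L=\lceil C_0\max(\log_2n,\ r/\alpha)\rceil,\qquad\ell=L^{20},\qquad T=L^{70},\qquad U=\theta L^{160}.$$
Write $\pi_u=\pi_u^T$. The Green function $g(x,y)=T\pi_x(y)/\mu(y)$ is symmetric. Call a vertex $s$ *spreading* if
$$\mathbb E_{u\sim\pi_s^\ell}\|\pi_u-\pi_s\|_1\le L^{-9}\qquad\text{and}\qquad\sum_x\big(\pi_s^\ell(x)-\mu(x)/U\big)_+\le L^{-1}.$$

### 7.2 Large pieces

**Lemma 10.** *Let $\eta\ge L^{-4}$, and let $A$ be the union of the $\eta$-pieces of volume at least $2U$.*

1. *The non-spreading vertices of $A$ have volume $O(n/L^2)$.*
2. *For every $x$, we have $\sum_{y\in A}\mu(y)g(x,y)^2=O(\eta^{-4})$.*

*Proof.* Let $h\ge0$ be a function whose support in $A$ has volume $\upsilon$, with $1\le\upsilon\le U$. Put $\phi=\eta/\log_2^2(2\upsilon)\ge L^{-6}$. Apply expansion to the level sets of $h$ in each piece and integrate. This gives
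$$\phi\sum_{u\in A}\mu(u)h(u)\le\sum_{uv\in E(\Gamma[A])}w|h(u)-h(v)|.\tag{5}$$
Let $\mathcal E(h,h')=\sum_{uv\in E(\Gamma)}w(h(u)-h(v))(h'(u)-h'(v))$. Applying (5) to $h^2$ and using Cauchy–Schwarz gives
$$\sum_{u\in A}\mu(u)h(u)^2\le2\phi^{-2}\mathcal E(h,h).\tag{6}$$

*Part 1.* By (3), stationarity and the triangle inequality along an $\ell$-walk,
$$\sum_s\mu(s)\,\mathbb E_{u\sim\pi^\ell_s}\|\pi_u-\pi_s\|_1=O(\ell n\sqrt{L/T})=O(nL^{-14}).$$
Next put $h_x(s)=(\pi_s^\ell(x)/\mu(x)-1/U)_+$. Its support has volume at most $U$, because $\sum_s\mu(s)\pi_s^\ell(x)=\mu(x)$. Apply (5) to $h_x$, multiply by $\mu(x)$, and sum over $x$:
$$\sum_{s\in A}\mu(s)\sum_x\big(\pi_s^\ell(x)-\mu(x)/U\big)_+\le L^6\sum_{uv\in E(\Gamma)}w\|\pi_u^\ell-\pi_v^\ell\|_1=O(nL^{-3}).$$
Markov's inequality, applied to both bounds, proves part 1.

*Part 2.* Put $F=g(x,\cdot)$, $\Lambda=\sum_{y\in A}\mu(y)F(y)^2$ and $V(z)=\mu\{y\in A:F(y)>z\}$. Then $V(z)\le\min(T/z,\Lambda/z^2)$. In particular $V(z)\le T^2\le U$ for $z\ge1/T$.

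Since $(I-(1-\frac1T)P)F=1_x/\mu(x)$, every function $h$ satisfies
$$h(x)=\tfrac1T\langle F,h\rangle_\mu+(1-\tfrac1T)\mathcal E(F,h).$$
Take $h=\min\{(F-z)_+,z\}$. This is a nondecreasing 1-Lipschitz function of $F$, so $\mathcal E(h,h)\le\mathcal E(F,h)\le2z$. For $z\ge1/T$, inequality (6) and the bound $\log_2^4(2\upsilon)=O(\upsilon^{1/4})$ give
$$z^2V(2z)=O(\eta^{-2}zV(z)^{1/4}),\qquad\text{so}\qquad V(2z)=O(\eta^{-2}\Lambda^{1/4}z^{-3/2}).$$
As $\mu\ge1$, we have $F\le\sqrt\Lambda$ on $A$. Splitting the integral at $2/T$,
$$\Lambda=\int_0^{\sqrt\Lambda}2zV(z)\,dz\le4+O(\eta^{-2}\sqrt\Lambda).$$
Hence $\Lambda=O(\eta^{-4})$. ∎

### 7.3 Collisions

**Procedure Collide$(s,Q)$.** Draw independent terminals $u_1,\ldots,u_r\sim\pi_s^\ell$. For each ordered pair $i\ne j$, run a batch of $Q$ independent $T$-walks from $u_i$.

The expected cost is $O(r^2QT)$. The idea of joining terminals by colliding walks is from [KSS1]. To avoid logarithmic losses we count weighted intersections along entire walks, in the spirit of [LPS].

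**Lemma 11.** *Let $s$ be spreading. Let $B$ satisfy $\pi_s(B)\ge\beta\ge L^{-8}$ and $\sum_{y\in B}\mu(y)g(x,y)^2\le\Lambda$ for all $x$. If*
$$Q\ge C_1r^2\beta^{-2}\big(1+\sqrt{\Lambda n}/T\big)$$
*for a large absolute constant $C_1$, then Collide$(s,Q)$ exposes a $K_r$-minor with probability at least $1/2$.*

*Proof.* Write $p=\pi_s$ and $\sigma(u)=\min\{\pi_s^\ell(u),\mu(u)/U\}$. Call $u$ *close* if $\|\pi_u-p\|_1\le\beta/16$. For the analysis, independently *keep* each terminal $u_i$ with probability $\sigma(u_i)/\pi_s^\ell(u_i)$. Since $s$ is spreading, all terminals are close and kept with probability at least $1-17r/L$.

*Two batches intersect.* Fix close vertices $u,v$. Let $S$ be the set of $x\in B$ with
$$p(x)\ge\frac{\beta\mu(x)}{12n}\qquad\text{and}\qquad\pi_u(x),\pi_v(x)\in[p(x)/2,\,2p(x)].$$
These conditions exclude $p$-mass at most $\beta/4+\beta/8+\beta/8$, so $p(S)\ge\beta/2$.

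Let $W,W'$ be independent $T$-walks from $u,v$, and let $N_W(x)$ count the visits of $W$ to $x$. Define
$$z(W,W')=\sum_{x\in S}\frac{N_W(x)N_{W'}(x)}{p(x)}.$$
Then $\mathbb Ez\ge\beta T^2/8$. Also $\mathbb E[z\mid W]\le2T|W|$, and likewise for $W'$.

For $x,y\in S$, the Markov property at the earlier of two visits gives
$$\mathbb E[N_W(x)N_W(y)]\le2Tg(x,y)\big(p(x)\mu(y)+p(y)\mu(x)\big).$$
The same holds for $W'$. Therefore
$$\mathbb Ez^2\le16T^2\sum_{x,y\in S}p(x)\,g(x,y)^2\,\frac{\mu(y)^2}{p(y)}\le\frac{192\,T^2\Lambda n}\beta.$$
Let $Z$ be the sum of $z$ over the $Q^2$ pairs of walks from two batches. Only pairs that share a walk are correlated, so $\operatorname{Var}Z\le Q^2\mathbb Ez^2+16Q^3T^4$. By Chebyshev's inequality,
$$\Pr[Z<\mathbb EZ/2]=O\Big(\frac{\Lambda n}{\beta^3Q^2T^2}+\frac1{\beta^2Q}\Big)\le\frac1{10r^2}.$$

If $Z\ge\mathbb EZ/2$, select one pair with probability $z/Z$. The selected walks intersect. For any fixed trajectory $\omega$, the probability that a pair is selected and its walk from $u$ equals $\omega$ is at most
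$$\frac{Q^2\Pr_u[\omega]\cdot2T|\omega|}{\mathbb EZ/2}\le\frac{32|\omega|}{\beta T}\Pr_u[\omega].\tag{7}$$
The same bound holds for $v$. Apply this selection to the batches $(i,j)$ and $(j,i)$, and call the selected walks $W_{ij}$ and $W_{ji}$.

*There are no unwanted intersections.* Put $\psi(y)=\sum_u\sigma(u)\,\mathbb E_u[|W|N_W(y)]$. Since $\sigma\le\mu/U$ and $\mu$ is stationary,
$$\psi(y)\le2T^2\theta/U,\qquad\sum_y\psi(y)\le2T^2.$$
Suppose $i\ne k$ and $\{i,j\}\ne\{k,l\}$. Given the terminals, $W_{ij}$ and $W_{kl}$ are selected independently. The terminals $u_i,u_k$ are also independent. By (7), the probability that all terminals are close and kept, and that these two walks are selected and intersect, is at most
$$\Big(\frac{32}{\beta T}\Big)^2\sum_y\psi(y)^2\le\frac{4096\,T^2\theta}{\beta^2U}\le4096L^{-4}.$$
There are at most $r^4$ such pairs. So with probability at least $1/2$, all selections occur, each $W_{ij}$ meets $W_{ji}$, and no other selected walks from different terminals meet.

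On this event $u_i\notin W_{ji}$, since $u_i\in W_{ik}$ for a third index $k$. For $i<j$, stop $W_{ij}$ just before it first meets $W_{ji}$. The sets $\bigcup_{j\ne i}V(W_{ij})$, for $i=1,\ldots,r$, are now connected, disjoint and pairwise adjacent through exposed edges. ∎

## 8. Proof of Theorem A

The tester reads the whole graph if $n<n_0(r,\varepsilon)$, which accounts for the term $f$. Otherwise it proceeds as below, stopping if it exceeds a large constant times the stated expected cost. It rejects only on exposing a witness, so we need only analyse $\varepsilon$-far inputs.

Such an input has $\operatorname{dist}(G)\ge\max(\varepsilon n,\ m-\kappa n)$. Hence
$$\operatorname{dist}(G)\ge3\gamma(n+m),\qquad\text{where }\gamma=\varepsilon/(3\kappa+6).$$
Put $\alpha=c\gamma$ for a small absolute constant $c$.

### Sampling

Since $m>\varepsilon n$, the following two results apply.

- With $O(\sqrt{n/\varepsilon})$ degree queries, one can estimate $m$ within a constant factor with probability $0.99$ (Feige [Fe]).
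- Given such an estimate, one can sample an edge so that every edge has probability at least $1/(2m)$. This takes $O(n/\sqrt m)=O(\sqrt{n/\varepsilon})$ expected queries (Eden and Rosenbaum [ER]).

So we may choose $a$ with $1+m/n\le a=O(1+m/n)$ and use the notation of §7. A *start* is, with equal probability, a uniform vertex or a random endpoint of a sampled edge. It equals $v$ with probability $\Omega(\mu(v)/n)$.

### The tester

For $0\le j\le\lceil\log_2n\rceil$, put
$$\theta_j=2^jL^{200},\qquad V_j=\{v:\mu(v)\le\theta_j\},\qquad U_j=\theta_jL^{160}.$$
The last set $V_j$ is $V(G)$. Let $Q_j$ be the least integer allowed by Lemma 11 for the parameters
$$(\beta,\Lambda)=\begin{cases}(\alpha,\ O(\alpha^{-4}))&\text{if }j=0,\\(L^{-8},\ T^2L^{-200})&\text{if }j\ge1,\end{cases}$$
where the constant for $j=0$ is the one from Lemma 10.

1. Draw $O(1/\alpha)$ starts. For each start $s$ and each $j$ with $s\in V_j$, run Collide$(s,Q_j)$ in $G[V_j]$.
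2. Put $D=L^{361}$ and $M=\lceil C(r,\gamma)\log D\rceil$, with $C$ from Proposition 7. Run Lemma 2 with parameters $D$, $M$ and $\gamma/M^2$.

For one start, scale $0$ costs $O(r^4\alpha^{-4}\sqrt n)+L^{O(1)}$. Each of the fewer than $L$ other scales costs $O(L^{90}(1+L^{-100}\sqrt n))$. Since $M=O_{r,\varepsilon}(\log\log n)$, step 2 costs $\exp(O_{r,\varepsilon}((\log\log n)^4))$. So for $n\ge n_0$ the expected total is $O(r^4\alpha^{-5}\sqrt n)$.

### Correctness

Call $s$ *good* if at least one of its runs of Collide exposes a $K_r$-minor with probability at least $1/2$. If the good vertices have volume at least $\alpha n$, then step 1 succeeds with probability at least $0.9$. Assume they have smaller volume. We show that step 2 then succeeds.

Build a graph $G'$, starting from $G$, in stages $j=0,1,\ldots$. In stage $j$, apply Lemma 9 to the current graph $G'[V_j]$, with $\eta=\alpha$ for $j=0$ and $\eta=L^{-4}$ otherwise. Let $A_j$ be the union of the pieces of volume at least $2U_j$. Then delete all edges of $G'$ that meet $A_j$.

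The sets $A_j$ are disjoint. After stage $j$, every component of $G'[V_j]$ has volume less than $2U_j$.

**Claim.** *The vertices of $A_j$ that are not good have volume at most $3\alpha n+O(n/L^2)$ if $j=0$, and $O(n/L^2)$ if $j\ge1$.*

*Proof.* For $j=0$, apply (4) and Lemmas 10 and 11 with $B=A_0$ and $\beta=\alpha$.

For $j\ge1$, work with walks in $G[V_j]$. Take $B=V_j\setminus V_{j-1}$ and $\beta=L^{-8}$. Since $\mu>L^{200}$ on $B$,
$$\sum_{y\in B}\mu(y)g(x,y)^2=T^2\sum_{y\in B}\frac{\pi_x(y)^2}{\mu(y)}\le T^2L^{-200}.$$
Put $F(s)=\pi_s(B)$. By Lemmas 10 and 11, it suffices to show that $\{s\in A_j:F(s)<\beta\}$ has volume $O(n/L^2)$. Inequality (4) handles the part inside $B$.

In the graph formed by the stage-$j$ pieces, each component of $A_j\setminus B$ has volume less than $2U_{j-1}=U_j$, by stage $j-1$. This is at most half the volume of its piece. Splitting a set into components, we see that *every* $S\subseteq A_j\setminus B$ has boundary weight at least $L^{-6}\mu(S)$ in this graph.

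Define $h=(2\beta-F)_+$ on $A_j\setminus B$ and $h=0$ on $B$. Along an edge of the pieces, $h$ changes by no more than $F$ does, unless the edge has an endpoint $x\in B$ with $F(x)<2\beta$. In that case $h$ changes by at most $2\beta$. By (4), these exceptional edges have total weight at most $6\beta n$. Integrating over the level sets of $h$ and using (3), we get
$$L^{-6}\beta\,\mu\{s\in A_j\setminus B:F(s)<\beta\}\le O(n\sqrt{L/T})+12\beta^2n.$$
So this volume is $O(n/L^2)$. ∎

By the claim, $\mu(\bigcup_jA_j)\le4\alpha n+O(n/L)$. The applications of Lemma 9 delete weight at most $5\alpha n+5n/L^3$. So the total deleted weight is $O(\alpha n)$, which amounts to $O(\alpha(n+m))$ edges. For small $c$ it follows that
$$\operatorname{dist}(G')\ge2\gamma(n+m).$$

For $j\ge1$, each component of $G'[V_j]$ has fewer than $2U_j/\theta_{j-1}=4L^{160}$ vertices outside $V_{j-1}$. Each component of $G'[V_0]$ has fewer than $2L^{360}$ vertices. Hence $G'$ has treedepth at most $4L^{161}+2L^{360}\le D$.

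Take a maximal family of edge-disjoint witnesses of order at most $M$ in $G'$. By Proposition 7, deleting their edges leaves a graph at distance at most $\gamma m$ from $\mathcal P$. So the family has at least $\gamma(n+m)/M^2$ members. By Lemma 2, step 2 succeeds with probability at least $0.9$.

Allowing for a failed estimate of $m$ and for the query cutoff, the tester rejects with probability at least $2/3$. ∎

## 9. Proof of Theorem B

We may assume that $d\ge2$ and that $H$ has an edge. Put $r=\max(4,|V(H)|)$. Use §7 with $a=d$, $\theta=2$ and $\alpha=c\varepsilon$. Then $\Gamma=G$ and $1\le\mu\le2$. Call a cost *affordable* if it is at most $(rd/\varepsilon)^{O(1)}\sqrt n$. In particular, $dL^{O(1)}$ is affordable.

There are two parameter ranges.

- **Range I:** $rd/\varepsilon\le\sqrt{\log n}$. Here $L=O(\log n)$. Put $\eta=\alpha$.
- **Range II:** $rd/\varepsilon>\sqrt{\log n}$. Here $L=(rd/\varepsilon)^{O(1)}$. Put $\eta=L^{-4}$.

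Suppose $\operatorname{dist}(G)>\varepsilon dn$. Decompose $G$ into $\eta$-pieces, and let $A$ be the union of those of volume at least $2U$.

If $\mu(A)\ge5\alpha n$, then (4) and Lemma 10 give $\Omega(\alpha n)$ vertices that satisfy Lemma 11 with $B=A$, $\beta=\alpha$ and $\Lambda=O(\eta^{-4})$. Running Collide from $O(1/\alpha)$ uniform vertices is affordable and succeeds with probability at least $0.9$.

Now assume $\mu(A)<5\alpha n$. We construct a subgraph $G'$, missing $O(\alpha dn)$ edges, with the following property.

> $(*)$ Each component has at most $s=L^{O(1)}$ vertices. Starting from any of them, all its edges can be exposed at affordable cost with probability at least $1/2$.

*Range I.* Keep the edges of the pieces outside $A$. In such a piece, the volume of a ball grows by a factor $1+\Omega(\alpha/\log^2L)$ per step until it exceeds half the volume of the piece. So the diameter is $O(\alpha^{-1}\log^3L)$. Breadth-first search in $G$ to that depth costs
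$$d^{O(\alpha^{-1}\log^3L)}=\exp\big(O(\sqrt{\log n}\,\log^3L)\big)=O(\sqrt n).$$

*Range II.* Put $p_u=\pi_u^{L^3}$ and $\delta=\alpha/U$. A stationary $L^3$-walk crosses an edge deleted by Lemma 9 with probability $O(L^3\eta)=O(\alpha)$. Each piece outside $A$ has fewer than $2U$ vertices. Therefore
$$\sum_u\mu(u)\,p_u\{x:p_u(x)<\delta\}=O(\alpha n).$$
Draw labels $c(u)\sim p_u$ by Lemma 1. Delete from $G$ the edges whose endpoints have different labels, and all edges at vertices $u$ with $p_u(c(u))<\delta$. By (3) and the last display, some outcome deletes weight $O(\alpha n)$. Let $G'$ be the result.

A component of $G'$ that has an edge has a common label $x$. All its vertices $u$ satisfy $p_u(x)\ge\delta$, and hence $p_x(u)\ge\delta/2$. So it has at most $2/\delta$ vertices. To expose it from one of them, run $L^{O(1)}$ independent $L^3$-walks, then run $L^{O(1)}$ more from each endpoint, and read the adjacency lists of all vertices reached. This proves $(*)$.

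In both ranges, $\operatorname{dist}(G')>\varepsilon dn/2$ for small $c$. Let $H_i$ be a component of $H$ that has an edge. The components of $G'$ containing an $H_i$-minor cover at least $\varepsilon n/2$ vertices, because deleting their edges makes $G'$ $H$-minor-free.

If $n<8rs/\varepsilon$, reading all of $G$ is affordable. Otherwise any $r$ components of $G'$ cover at most $\varepsilon n/8$ vertices. Explore as in $(*)$ from $O(r\varepsilon^{-1}\log r)$ uniform vertices. With probability at least $0.9$, this exposes the minors $H_i$ in distinct components of $G'$. At least $r$ vertices remain to serve as the isolated vertices of $H$, so an $H$-minor is exposed.

The tester runs both the collision step and the exploration step for its parameter range, with a query cutoff as before. ∎
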